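\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\usepackage[margin=1.25in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{examples}[theorem]{Examples}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cP}{\mathcal P}
\newcommand{\cO}{\mathcal O}
\newcommand{\one}{\mathbf 1}
\newcommand{\id}{\mathrm{id}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\od}{\mathrm{od}}
\newcommand{\KP}{\mathrm{KP}_{\mathbb Q}}
\DeclareMathOperator{\coker}{coker}

\begin{document}

\title{Moves on $k$-graphs and the limits of geometric classification}
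\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Eckhardt, Fieldhouse, Gent, Gillaspy, Gonzales and Pask found four moves on $k$-graphs which preserve Morita equivalence, as a first step towards a complete list. We derive all four from a single move, contraction, and use it to obtain splittings which generate gauge-equivariant, diagonal-preserving stable isomorphism for finite $k$-graphs without sinks or sources. We then prove that for $k\ge2$ no effective list of moves generates Morita equivalence: the finite $k$-graphs whose $C^*$-algebra is $\cO_2$ do not form a recursively enumerable set. For $k=2$ we determine which simple algebras behave in this way. The Morita class of a finite $2$-graph with simple $C^*$-algebra is decidable if $K_0$ has odd rank, and is not recursively enumerable if $K_0$ has even rank.
\end{abstract}

\maketitle

\section{Introduction}

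The Kirchberg--Phillips theorem \cite{Phi} classifies a large family of simple purely infinite $C^*$-algebras by $K$-theory. For the $C^*$-algebras of directed graphs there is also a geometric classification. S\o rensen \cite{Sor} showed that Morita equivalence of simple unital graph algebras is generated by a short list of moves on the graphs. Eilers, Restorff, Ruiz and S\o rensen \cite{ERRS} extended this to all unital graph algebras, and showed that Morita equivalence of such algebras is decidable.

The search for a similar list for the higher-rank graphs of Kumjian and Pask \cite{KP} was begun by Eckhardt et al.\ \cite{EFG}. They proved that in-splitting, delay, sink deletion and reduction preserve the Morita equivalence class of the $C^*$-algebra of a row-finite, source-free $k$-graph. Lippert \cite{Lip} later weakened the hypotheses for reduction. Versions of out-splitting were given by Listhartke (see \cite{Lip}) and by Amann, Gallagher, Norton and Ruiz \cite{AGNR}, and Brooker et al.\ \cite{BGG} related in-splitting of $2$-graphs to textile systems. These papers enlarge or study the list, but do not decide whether it can be completed.

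We enlarge the list until it is complete for a natural finer equivalence relation, and we prove that it can never be completed for Morita equivalence. The latter statement covers every finite list of moves whose hypotheses can be checked, and whose outputs can be computed, by an algorithm. It holds in every rank $k\geq 2$, and already for simple algebras. So even S\o rensen's theorem has no effective analogue in higher rank.

Several of our ideas have earlier sources. Contraction is modelled on the construction of Crisp and Gow \cite{CG} for directed graphs, and regrading by a functor to $\Z^k$ is used in \cite{EFG,Lip}. Our decomposition of conjugacies follows the pattern of Williams' theorem \cite{Wil}; see \cite{JM} for two-dimensional shifts, and \cite{DS} for the use of bipartite graphs to produce complementary corners. Undecidability enters through a theorem of Kari and Ollinger \cite{KO} on reversible cellular automata, which Belk and Bleak \cite{BB} have used in a similar spirit for the group $2V$. The link between automorphisms of shifts and commuting matrices goes back to Nasu \cite{Nas}.

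The paper is arranged as follows. Section \ref{sec:not} collects the results that we quote. Section \ref{sec:con} introduces contraction. We check that it produces a $k$-graph (Theorem \ref{thm:conKG}) whose algebra is a full corner of the original one (Theorem \ref{thm:conME}), and that it includes delay, sink deletion and reduction. In Section \ref{sec:split} we replace the pairing condition of \cite{EFG} by a weaker one. The resulting splittings are again built from contractions (Theorem \ref{thm:splitME}), and they generate exactly gauge-equivariant, diagonal-preserving stable isomorphism (Theorem \ref{thm:Williams}). Section \ref{sec:per} encodes cellular automata in factorization rules. As a by-product, periodicity of one-vertex $2$-graphs is undecidable (Theorem \ref{thm:onevertex}), so the combinatorial criterion asked for by Davidson and Yang \cite[\S3]{DY} cannot be an algorithmic one. Section \ref{sec:inc} contains the main results. Theorem \ref{thm:dichotomy} shows that the parity of the rank of $K_0$ determines whether a simple Morita class of finite $2$-graphs is decidable. Theorem \ref{thm:main} shows that, for each $k\ge2$, any effective list of moves breaks the class of $\cO_2$ into infinitely many pieces.

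\section{Notation}\label{sec:not}

We use the conventions of \cite{KP,EFG}. In particular $\lambda\mu$ is defined when $s(\lambda)=r(\mu)$, and an edge of degree $e_i$ has \emph{color} $i$. \emph{All $k$-graphs are row-finite and source-free.} A $k$-graph is \emph{finite} if it has finitely many vertices. It is then specified by finitely many edges and commuting squares, and this is how it is given to an algorithm. We write $d_i$ for the $i$th coordinate of $d$, and $\one=(1,\dots,1)$. The vertex matrices are $M_i(v,w)=|v\Lambda^{e_i}w|$, and $M^n=\prod_iM_i^{n_i}$.

The one-sided and two-sided infinite path spaces are $\Lambda^\infty$ and $\Lambda^\Delta$, with shifts $\sigma^n$. The segment of a path $x$ between positions $m\le n$ is $x(m,n)$, and $x(n)=x(n,n)$. The paths $x(0,n)$ are the \emph{prefixes} of $x$. The set $Z(\lambda)\subseteq\Lambda^\infty$ of paths with prefix $\lambda$ is nonempty, compact and open.

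The generators of $C^*(\Lambda)$ are $s_\lambda$, and its \emph{diagonal} $D_\Lambda$ is the closed span of the projections $s_\lambda s_\lambda^*$. Expanding to a common degree shows that
\begin{equation}\label{eq:partition}
Z(v)=Z(\lambda_1)\sqcup\dots\sqcup Z(\lambda_m)\quad\Longrightarrow\quad s_v=\sum_j s_{\lambda_j}s_{\lambda_j}^*.
\end{equation}
Any functor $R:\Lambda\to\Z^k$ gives an action $s_\lambda\mapsto z^{R(\lambda)}s_\lambda$ of $\mathbb T^k$ \cite[Lemma 2.9]{EFG}; for $R=d$ this is the gauge action. The gauge-invariant uniqueness theorem \cite[Theorem 3.4]{KP} says that a $*$-homomorphism on $C^*(\Lambda)$ is injective if it kills no $s_v$ and intertwines the gauge action with some action on its target.

Suppose that $\Lambda$ is finite and $C^*(\Lambda)$ is simple. As $\Lambda$ contains a cycle, $C^*(\Lambda)$ is purely infinite \cite[Corollary 5.7]{ES}. It is also nuclear and satisfies the UCT \cite[Theorem 5.5]{KP}. The Kirchberg--Phillips theorem therefore gives the following.

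\begin{theorem}\cite{Phi}\label{thm:KPh}
Two simple $C^*$-algebras of finite higher-rank graphs are Morita equivalent if and only if their $K_0$-groups and their $K_1$-groups are isomorphic. If both groups vanish, the algebra is isomorphic to $\cO_2$.
\end{theorem}

For commuting endomorphisms $X,Y$ of an abelian group $N$, let $H_2,H_1,H_0$ be the homology groups of the Koszul complex
\[
0\to N\xrightarrow{\ a\mapsto(-Ya,Xa)\ }N^2\xrightarrow{\ (a,b)\mapsto Xa+Yb\ }N\to0 .
\]
We need two elementary properties.
\begin{enumerate}
\item[(H1)] The groups are unchanged if we exchange $X$ and $Y$, or replace $Y$ by $Y+WX$ where $W$ commutes with $X$ and $Y$.
\item[(H2)] Let $X'$ and $X''$ be the maps induced by $X$ on $\ker Y$ and $\coker Y$. Then $H_2=\ker X'$ and $H_0=\coker X''$, and there is an exact sequence $0\to\coker X'\to H_1\to\ker X''\to0$.
\end{enumerate}

\begin{theorem}\cite[Proposition 3.16]{Eva}\label{thm:Evans}
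Let $\Lambda$ be a finite $2$-graph, and take $X=1-M_1^t$ and $Y=1-M_2^t$ on $\Z^{\Lambda^0}$. Then $K_0(C^*(\Lambda))\cong H_0\oplus H_2$ and $K_1(C^*(\Lambda))\cong H_1$.
\end{theorem}

We call $\Lambda$ \emph{strongly connected} if $v\Lambda w\neq\emptyset$ for all vertices $v,w$. A \emph{period} of such a $k$-graph is a nonzero $p\in\Z^k$ with $\sigma^p=\id$ on $\Lambda^\Delta$. The next lemma is well known.

\begin{lemma}\label{lem:period}
Let $\Lambda$ be finite and strongly connected. Then $C^*(\Lambda)$ is simple if and only if $\Lambda$ has no period. If $m,n\in\N^k$ and $m-n$ is a period, then $M^m=M^n$.
\end{lemma}

\begin{proof}
Every one-sided path extends to a two-sided one. So, for $m\ne n$, the element $m-n$ is a period exactly when $\sigma^m=\sigma^n$ on $\Lambda^\infty$. Since $\Lambda$ is cofinal, \cite[Theorem 3.1]{RS} says that $C^*(\Lambda)$ is nonsimple exactly when $\sigma^m=\sigma^n$ on $Z(v)$ for some vertex $v$ and some $m\neq n$. Every infinite path is a shift of one in $Z(v)$, so this identity then holds on all of $\Lambda^\infty$. Finally, for fixed $y\in Z(w)$, the entry $M^m(v,w)$ counts the $x\in Z(v)$ with $\sigma^mx=y$.
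\end{proof}

A set of finite objects is \emph{recursively enumerable} (r.e.) if some algorithm lists its members. A \emph{reversible cellular automaton} is a shift-commuting homeomorphism $F$ of $A^\Z$, where $A$ is a finite set with $|A|\ge2$. It is specified by local rules for $F$ and $F^{-1}$.

\begin{theorem}\cite{KO}\label{thm:KO}
It is undecidable whether a given reversible cellular automaton has finite order.
\end{theorem}

For each $t$ one can check whether $F^t=\id$, so the automata of finite order form an r.e.\ set. Hence \emph{those of infinite order do not}.

\section{Contraction}\label{sec:con}

The move in this section discards the vertices outside a set $V$, and measures length in one chosen color by counting visits to $V$. We first show that the result is a $k$-graph, and then compare the two $C^*$-algebras.

\begin{definition}
Let $\Lambda$ be a $k$-graph, $V\subseteq\Lambda^0$, and $i$ a color. A functor $c:\Lambda\to\Z$ is a \emph{clock} for $V$ in color $i$ if
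\begin{enumerate}
\item[(C1)] $c(f)=1_V(r(f))$ for every edge $f$ of color $i$;
\item[(C2)] $c(f)\le0$ for every edge $f$ of any other color;
\item[(C3)] every infinite sequence $f_1f_2\cdots$ of composable edges of color $i$ has $r(f_n)\in V$ for some $n$, and hence for infinitely many $n$.
\end{enumerate}
Let $d_c(\lambda)\in\Z^k$ be $d(\lambda)$ with its $i$th coordinate replaced by $c(\lambda)$. The \emph{contraction} of $\Lambda$ is the subcategory
\[
\Lambda_c=\{\lambda\in V\Lambda V: c(\lambda)\ge0\},
\]
with degree functor $d_c$.
\end{definition}

A functor $c$ is just an integer labelling of the edges which gives the two sides of each commuting square the same total. For finite $\Lambda$, condition (C3) says that $V$ meets every cycle of color $i$.

\begin{lemma}\label{lem:prefix}
For each $x\in\Lambda^\infty$ and $n\in\N^k$, exactly one prefix $\lambda$ of $x$ satisfies $s(\lambda)\in V$ and $d_c(\lambda)=n$.
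\end{lemma}

\begin{proof}
Put $n'=n-n_ie_i$. Such a prefix must have degree $n'+te_i$ for some $t\in\N$. Let $g(t)=c(x(0,n'+te_i))$. By (C2), $g(0)\le0$. By (C1), $g(t+1)-g(t)=1_V(x(n'+te_i))$. By (C3), $g(t)\to\infty$. So exactly one $t$ has $g(t)=n_i$ and $g(t+1)=n_i+1$, and these two equations are the required conditions.
\end{proof}

\begin{theorem}\label{thm:conKG}
The contraction $(\Lambda_c,d_c)$ is a row-finite, source-free $k$-graph with vertex set $V$.
\end{theorem}

\begin{proof}
Lemma \ref{lem:prefix} with $n=0$ shows that the elements of degree $0$ are the vertices in $V$. Suppose $\lambda\in\Lambda_c$ and $d_c(\lambda)=m+n$ with $m,n\in\N^k$. Choose $x\in Z(\lambda)$. Let $\mu$ be the prefix of $x$ in $\Lambda_c^m$, and let $\nu$ be the prefix of $\sigma^{d(\mu)}x$ in $\Lambda_c^n$. Both $\mu\nu$ and $\lambda$ are prefixes of $x$ in $\Lambda_c^{m+n}$, so they are equal. If $\lambda=\mu'\nu'$ is another such factorization, then $\mu'=\mu$ by the lemma, and $\nu'=\nu$ by cancellation in $\Lambda$.

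For $v\in V$, the lemma says that the sets $Z(\lambda)$, $\lambda\in v\Lambda_c^n$, partition the nonempty compact set $Z(v)$. Hence $v\Lambda_c^n$ is finite and nonempty.
\end{proof}

\begin{theorem}\label{thm:conME}
Let $P_V=\sum_{v\in V}s_v\in M(C^*(\Lambda))$. The inclusion $\Lambda_c\subseteq\Lambda$ induces an isomorphism of $C^*(\Lambda_c)$ onto $P_VC^*(\Lambda)P_V$ which carries $D_{\Lambda_c}$ onto $P_VD_\Lambda$. This corner is full, so $C^*(\Lambda_c)$ is Morita equivalent to $C^*(\Lambda)$.
\end{theorem}

\begin{proof}
By Lemma \ref{lem:prefix} and \eqref{eq:partition}, $\{s_\lambda:\lambda\in\Lambda_c\}$ is a Cuntz--Krieger $\Lambda_c$-family. The resulting homomorphism into $P_VC^*(\Lambda)P_V$ intertwines the gauge action with the action given by $d_c$, so it is injective.

For $w\in\Lambda^0$ and $N\in\N$, let $F(w,N)$ be the set of $\eta\in w\Lambda V$ with $d_c(\eta)=Ne_i$. As before, this set is finite and
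\[
s_w=\sum_{\eta\in F(w,N)}s_\eta s_\eta^* .
\]
Thus the ideal generated by the corner contains every $s_w$, and the corner is full.

The corner is densely spanned by the elements $s_\mu s_\nu^*$ with $\mu,\nu\in V\Lambda w$ for some $w$. Take $N\ge\max\{0,-c(\mu),-c(\nu)\}$. Then $s_\mu s_\nu^*=\sum_{\eta\in F(w,N)}s_{\mu\eta}s_{\nu\eta}^*$, and all the paths $\mu\eta,\nu\eta$ lie in $\Lambda_c$. This proves surjectivity. The case $\mu=\nu$ gives the assertion about diagonals.
\end{proof}

\begin{examples}\label{ex:old}
We use the notation of \cite[\S\S4--6]{EFG}, and the fact that a degree-preserving functor between $k$-graphs is an isomorphism if it is bijective on vertices and edges.
\begin{enumerate}
\item \emph{Delay.} In $\Lambda_D$ take $V=\Lambda^0$ and $i=1$. Let $c=1$ on the edges $g^2$ and on the undelayed edges of color $1$, and $c=0$ on all other edges. Opposite edges in each square of $\Lambda_D$ get the same value, so $c$ is a clock. The edges of the contraction are the paths $g^2g^1$ and the undelayed edges of $\Lambda$. Hence $(\Lambda_D)_c\cong\Lambda$.
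\item \emph{Sink deletion.} Let $v$ emit no edge of color $i$, and let $V=\{w:w\Lambda v=\emptyset\}$. Then $r(f)\in V$ implies $s(f)\in V$, and every edge of color $i$ has its source in $V$. So $c(\lambda)=d_i(\lambda)+1_V(r(\lambda))-1_V(s(\lambda))$ is a clock, and $\Lambda_c=V\Lambda V=\Lambda_S$.
\item \emph{Reduction.} Suppose that $v$ has no loop of color $i$, and that $s(a)=v\iff s(a')=v$ for each commuting square $ab=a'b'$. Then $c(f)=d_i(f)-1_{\{v\}}(r(f))$ on edges defines a clock for $V=\Lambda^0\setminus\{v\}$. The hypotheses for reduction at $v$ imply these two conditions. Under those hypotheses, let $h$ be the edge of color $i$ with source $v$. The edges of $\Lambda_c$ are the edges not incident with $v$ and the paths $hg$ with $g\in v\Lambda^1$, so $\Lambda_c\cong\Lambda_R$. Our two conditions alone allow $v$ to emit and receive many edges of each color.
\item For $k\geq2$ and $V=\Lambda^0$, the functor $c=d_1-d_2$ is a clock in color $1$. The contraction replaces the edges of color $2$ by the paths of degree $e_1+e_2$.
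\end{enumerate}
\end{examples}

\section{Splitting}\label{sec:split}

The in-splitting of \cite[\S3]{EFG} partitions the edges of all colors at a single vertex, and may be unavailable at every vertex. We instead partition the edges of a single color at all vertices.

\begin{definition}
A \emph{splitting partition} in color $i$ is a partition $\cP$ of $\Lambda^{e_i}$ with the following properties. The edges in each block $P$ have a common range $r(P)$. For each edge $f$ with $s(f)=r(P)$, the edges $(fg)(0,e_i)$, $g\in P$, lie in a single block.

By induction, for each $\lambda\in\Lambda r(P)$ the edges $(\lambda g)(0,e_i)$, $g\in P$, lie in a single block $\lambda\cdot P$. The \emph{in-splitting} of $\Lambda$ is
\[
\Lambda_\cP=\{(\lambda,P):s(\lambda)=r(P)\},
\]
where $(\lambda,P)$ has source $P$, range $\lambda\cdot P$ and degree $d(\lambda)$, and $(\lambda,\mu\cdot P)(\mu,P)=(\lambda\mu,P)$. If $\Lambda$ is finite and has no sinks, an \emph{out-splitting} of $\Lambda$ is the opposite of an in-splitting of $\Lambda^\op$.
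\end{definition}

\begin{example}
If $\mathcal E_1,\mathcal E_2$ satisfy the pairing condition of \cite{EFG} at $v$, take as blocks the two sets $\mathcal E_j\cap\Lambda^{e_i}$ and the sets $w\Lambda^{e_i}$ for $w\ne v$. Then $\Lambda_\cP$ is the in-splitting $\Lambda_I$ of \cite{EFG}. On the other hand, the partition into singletons is a splitting partition for every $k$-graph. This includes the $2$-graph of \cite[Examples 3.3(1a)]{EFG}, where the pairing condition cannot be met.
\end{example}

\begin{theorem}\label{thm:splitME}
The $k$-graphs $\Lambda$ and $\Lambda_\cP$ are contractions of a common $k$-graph $\Omega$, and $C^*(\Lambda)\cong C^*(\Lambda_\cP)$. A finite $k$-graph without sinks and any of its out-splittings are also contractions of a common $k$-graph.
\end{theorem}

\begin{proof}
Let $\Omega^0=\Lambda^0\sqcup\cP$. For $u\in\Lambda^0$ put $\bar u=u$, $\epsilon(u)=0$ and $Z_u=Z(u)$. For $u\in\cP$ put $\bar u=r(u)$, $\epsilon(u)=1$ and $Z_u=\bigcup_{g\in u}Z(g)$. Let $\Omega$ consist of the triples $(u,\lambda,w)$ such that
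\[
\lambda\in\bar u\Lambda\bar w,\qquad \lambda Z_w\subseteq Z_u,\qquad 2d_i(\lambda)+\epsilon(w)-\epsilon(u)\ge0,
\]
with composition $(u,\lambda,u')(u',\mu,w)=(u,\lambda\mu,w)$. The degree of $(u,\lambda,w)$ is $d(\lambda)$ with its $i$th coordinate replaced by $2d_i(\lambda)+\epsilon(w)-\epsilon(u)$.

If $\epsilon(w)=1$ or $d_i(\lambda)\ge1$, then $\lambda Z_w$ lies in $Z_P$ for a single block $P$. Consequently:
\begin{itemize}
\item[$(*)$] if $s(\lambda)=\bar w$, $\epsilon\in\{0,1\}$ and $2d_i(\lambda)+\epsilon(w)-\epsilon\ge0$, then exactly one $u$ has $\epsilon(u)=\epsilon$ and $(u,\lambda,w)\in\Omega$.
\end{itemize}
Let $(u,\lambda,w)$ have degree $m+n$. In any factorization $(u,\lambda_1,u')(u',\lambda_2,w)$ with degrees $m$ and $n$, the value $\epsilon'=\epsilon(u')$ is congruent to $\epsilon(w)+n_i$ modulo $2$, and
\[
d_i(\lambda_1)=\tfrac12(m_i+\epsilon(u)-\epsilon'),\qquad d_i(\lambda_2)=\tfrac12(n_i+\epsilon'-\epsilon(w)).
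\]
These are nonnegative integers with sum $d_i(\lambda)$, so there is exactly one choice of $\lambda_1,\lambda_2$. By $(*)$ there is then exactly one choice of $u'$, and exactly one $u''$ with $\epsilon(u'')=\epsilon(u)$ and $(u'',\lambda_1,u')\in\Omega$. Applying $(*)$ to $\lambda$ gives $u''=u$. So $\Omega$ has the factorization property. It is clearly row-finite. It is source-free because, for $x\in Z_u$, the triple $(u,x(0,\one),x(\one))$ has degree at least $\one$.

Edges of $\Omega$ of color $i$ change $\epsilon$, and all other edges preserve it. So if $V$ is either $\Lambda^0$ or $\cP$, then
\[
c(\omega)=\tfrac12\big(d_i(\omega)+1_V(r(\omega))-1_V(s(\omega))\big)
\]
is a clock for $V$. The contraction is $V\Omega V$ with its $i$th degree halved. This is $\Lambda$ in the first case and $\Lambda_\cP$ in the second. The edges of color $i$ with range in $\Lambda^0$ are the triples $a_P=(r(P),r(P),P)$, one for each block. Hence the multiplier $\sum_Ps_{a_P}$ is a partial isometry from $P_\cP$ to $P_{\Lambda^0}$, and the two corners given by Theorem \ref{thm:conME} are isomorphic.

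If $\Lambda$ is finite and has no sinks, the same is true of $\Omega$ and $\Lambda_\cP$. The clocks can then be defined by the same formula on $\Omega^\op$. Applying this with $\Lambda^\op$ in place of $\Lambda$ proves the last assertion.
\end{proof}

Thus all four moves of \cite{EFG} are composites of contractions and their inverses. To show that we have enough splittings, we use a relative version of the dual graphs of \cite{APS}. For a degree-preserving functor $\varphi:\Gamma\to\Lambda$ and $q\in\N^k$, let
\[
\Gamma(\varphi,q)=\{(\gamma,\mu):\gamma\in\Gamma,\ \mu\in\varphi(s(\gamma)\Gamma^q)\}.
\]
The pair $(\gamma,\mu)$ has degree $d(\gamma)$, source $(s(\gamma),\mu)$ and range $(r(\gamma),(\varphi(\gamma)\mu)(0,q))$. Composition is $(\gamma,\mu')(\gamma',\mu)=(\gamma\gamma',\mu)$. We write $\Gamma^{[q]}=\Gamma(\id,q)$, and identify its paths of degree $n$ with $\Gamma^{n+q}$.

\begin{lemma}\label{lem:dual}
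The $k$-graph $\Gamma(\varphi,q)$ is obtained from $\Gamma$ by finitely many in-splittings.
\end{lemma}

\begin{proof}
Since $\Gamma(\varphi,0)\cong\Gamma$, it suffices to pass from $q$ to $q+e_i$. The map $(g,\mu)\mapsto(r(g),\varphi(g)\mu)$ sends the edges of color $i$ in $\Gamma(\varphi,q)$ onto the vertices of $\Gamma(\varphi,q+e_i)$. Let $\cP$ be the partition into its fibers. All edges in the fiber over $(v,\nu)$ have range $(v,\nu(0,q))$.

Let $(g,\mu)$ be in this fiber, and let $s(\gamma)=v$. The prefix of degree $e_i$ of $(\gamma,\nu(0,q))(g,\mu)$ lies in the fiber over
\[
\big(r(\gamma),(\varphi(\gamma)\nu)(0,q+e_i)\big).
\]
This does not depend on $(g,\mu)$, and it is the range of $(\gamma,\nu)$ in $\Gamma(\varphi,q+e_i)$. So $\cP$ is a splitting partition, and $\Gamma(\varphi,q)_\cP\cong\Gamma(\varphi,q+e_i)$.
\end{proof}

\begin{theorem}\label{thm:Williams}
For finite $k$-graphs $\Gamma,\Lambda$ without sinks, the following are equivalent.
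\begin{enumerate}
\item Up to isomorphism, $\Gamma$ and $\Lambda$ are related by a finite sequence of in-splittings, out-splittings and their inverses.
\item The $\Z^k$-actions on $\Gamma^\Delta$ and $\Lambda^\Delta$ are topologically conjugate.
\item There is an isomorphism $C^*(\Gamma)\otimes\mathcal K\to C^*(\Lambda)\otimes\mathcal K$ which intertwines the gauge actions (taken to be trivial on $\mathcal K$) and carries $D_\Gamma\otimes c_0$ onto $D_\Lambda\otimes c_0$.
\end{enumerate}
\end{theorem}

\begin{proof}
The equivalence of (2) and (3) is due to Carlsen and Rout \cite[Theorem 6.1]{CR}.

Forgetting the blocks gives a conjugacy $\Lambda_\cP^\Delta\to\Lambda^\Delta$. Its inverse labels position $n$ of $x$ with the block containing $x(n,n+e_i)$. Passing to opposites handles out-splittings, so (1) implies (2).

Now let $\Phi:\Gamma^\Delta\to\Lambda^\Delta$ be a conjugacy. By compactness, after composing $\Phi$ with a shift we can find $q$ such that $x(0,q)$ determines $\Phi(x)(0,\one)$. Then $x(0,n+q)\mapsto\Phi(x)(0,n)$ is a well-defined degree-preserving functor $\Gamma^{[q]}\to\Lambda$. By Lemma \ref{lem:dual} we may replace $\Gamma$ by $\Gamma^{[q]}$. So we may assume that $\Phi(x)=\varphi\circ x$ for a degree-preserving functor $\varphi:\Gamma\to\Lambda$.

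Choose $p\in\N^k$ such that $\Phi(x)(-p,p)$ determines $x(0,\one)$. Put $\Gamma'=\Gamma(\varphi,p)$, and define $\psi:\Gamma'\to\Lambda$ by $\psi(\gamma,\mu)=\varphi(\gamma)$. Let $\Gamma''$ be the opposite of $(\Gamma')^\op(\psi^\op,p)$. By Lemma \ref{lem:dual}, $\Gamma''$ comes from $\Gamma$ by in-splittings followed by out-splittings.

A path of $\Gamma$ with source $v$ lifts to a path of $\Gamma'$ with any prescribed source $(v,\mu)$. Therefore $\Gamma''$ consists of the triples $(\lambda,\gamma,\mu)$ with $\lambda\in\varphi(\Gamma^pr(\gamma))$ and $\mu\in\varphi(s(\gamma)\Gamma^p)$. Those of degree $n$ are precisely the triples
\[
\big(\Phi(x)(-p,0),\ x(0,n),\ \Phi(x)(n,n+p)\big),\qquad x\in\Gamma^\Delta .
\]
The map $(\lambda,\gamma,\mu)\mapsto\lambda\varphi(\gamma)\mu$ is a degree-preserving functor $\Gamma''\to\Lambda^{[2p]}$. It is onto because $\Phi$ is onto. It is injective because $\Phi(x)(-p,n+p)$ determines $x(0,n)$. Since $\Lambda^{[2p]}$ comes from $\Lambda$ by in-splittings, (1) follows.
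\end{proof}

\section{Periodicity}\label{sec:per}

We now prepare to show that no further moves can complete the list. The aim of this section is to hide a cellular automaton in the factorization rule of a $2$-graph, while leaving ourselves free to choose the vertex matrices.

\begin{definition}
Let $E$ be a finite directed graph. A \emph{gate} on $E$ is a permutation $\Theta$ of the paths of length two which preserves ranges and sources. On bi-infinite paths $w=(w_j)_{j\in\Z}$, let $\Theta_\ev$ apply $\Theta$ to all the pairs $w_{2j}w_{2j+1}$, and let $\Theta_\od$ apply it to all the pairs $w_{2j-1}w_{2j}$. Put $B_\Theta=\Theta_\od\Theta_\ev$. A permutation of $T\times T$ is regarded as a gate on the one-vertex graph with edge set $T$.
\end{definition}

The first lemma is a form of the block representation of reversible automata. Its proof uses the conjugated swaps of \cite{Kar,ANW}.

\begin{lemma}\label{lem:gate}
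From a reversible cellular automaton $F$ one can compute a finite set $T$, with $|T|\geq 2$, and a permutation $\theta$ of $T\times T$, such that $B_\theta$ has finite order if and only if $F$ does.
\end{lemma}

\begin{proof}
Let $\rho\ge1$ be a radius for both $F$ and $F^{-1}$. For $J\subseteq\Z$, let $S_J$ act on $(x,y)\in A^\Z\times A^\Z$ by exchanging $x_j$ and $y_j$ for all $j\in J$. Put
\[
K_J=(F^{-1}\times\id)\,S_J\,(F\times\id).
\]
Then $K_{J\sqcup J'}=K_JK_{J'}$ and $S_\Z K_\Z=F\times F^{-1}$. The map $K_{\{j\}}$ changes only coordinates in $[j-3\rho,j+3\rho]$, and their new values depend only on their old values.

Group the coordinates into blocks $[6\rho m,6\rho(m+1))$, so that the alphabet becomes $C=(A\times A)^{6\rho}$. For $J_m=[6\rho m+3\rho,6\rho m+9\rho)$, the map $K_{J_m}$ applies a permutation $\kappa$ of $C\times C$ to blocks $m$ and $m+1$. This permutation is computable and does not depend on $m$. By continuity, $K_\Z=\kappa_\od\kappa_\ev$. Let $\kappa'$ be $\kappa$ followed by the exchange of $x$ and $y$ throughout both blocks. Then $F\times F^{-1}=\kappa'_\od\kappa_\ev$.

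Take $T=C\times C$, viewed as two layers. Let $\theta$ apply $\kappa$ to the first layer and $\kappa'$ to the second, and then exchange the layers. We get
\[
B_\theta=(\kappa'_\od\kappa_\ev)\times(\kappa_\od\kappa'_\ev).
\]
The second factor is conjugate to $\kappa'_\ev\kappa_\od$, which the shift conjugates to the first factor. So $B_\theta$ has the same order as $F$.
\end{proof}

Extending $\theta$ by the identity to a larger graph would create boundary effects, and these could change the order. We avoid them with the conveyor belt technique from symbolic dynamics (see, for example, \cite{BKS}).

\begin{lemma}\label{lem:belt}
Let $\theta$ be a permutation of $T\times T$, and let $L$ be a set of $|T|^2$ loops at one vertex of a finite graph $E$. One can compute a gate $\Theta$ on $E$ such that $B_\Theta$ has the same order as $B_\theta$, and $\Theta$ commutes with every automorphism of $E$ which fixes $L$ pointwise.
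\end{lemma}

\begin{proof}
Identify $L$ with $T\times T$, and call the two entries of a loop its top and bottom \emph{slots}. Define $\Theta$ on a path $fg$ as follows.
\begin{itemize}
\item If $f=(a,b)$ and $g=(a',b')$ are both in $L$, apply $\theta$ to $(a,a')$ and to $(b',b)$.
\item If only $f=(a,b)$ is in $L$, apply $\theta$ to $(a,b)$.
\item If only $g=(a',b')$ is in $L$, apply $\theta$ to $(b',a')$.
\end{itemize}
Edges outside $L$ are never altered. This is a gate with the stated commutation property.

Let $w$ be a bi-infinite path, and let $I$ be a maximal interval of positions occupied by loops from $L$. Neither $\Theta_\ev$ nor $\Theta_\od$ changes $I$. Whenever one of them applies $\theta$ to an ordered pair of slots over $I$, draw an arrow from the first slot to the second, and label it even or odd accordingly. The arrows run to the right along the top slots and to the left along the bottom slots, and turn around at each endpoint of $I$. Each slot has one incoming and one outgoing arrow, and these have opposite labels.

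The slots therefore form one cycle, one bi-infinite line, or two such lines. Read the entries along the arrows, starting at the tail of an even arrow and repeating periodically in the case of a cycle. This gives elements of $T^\Z$ on which $\Theta_\ev$ and $\Theta_\od$ act as $\theta_\ev$ and $\theta_\od$. Hence $B_\theta^t=\id$ implies $B_\Theta^t=\id$. For the converse, look at the top slots of paths which lie entirely in $L$.
\end{proof}

\begin{definition}
Let $E$ be a finite graph with at least two edges from each vertex to each vertex. Let $\alpha$ be an automorphism of $E$ which commutes with a gate $\Theta$. The $2$-graph $\Lambda(E,\alpha,\Theta)$ has vertex set $E^0$. Its edges of color $1$ are those of $E$. It has an edge $\hat f$ of color $2$ for each $f\in E^1$, with $r(\hat f)=r(f)$ and $s(\hat f)=\alpha(s(f))$. Its commuting squares are
\[
f\,\hat g=\hat h\,\alpha(h')\qquad\text{whenever }\Theta(fg)=hh'.
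\]
\end{definition}

This rule is a range- and source-preserving bijection between the two kinds of bicolored path, so it defines a $2$-graph \cite[\S6]{KP}. The vertex matrices are $M$ and $MQ$, where $M$ is the vertex matrix of $E$ and $Q$ is the permutation matrix with $Q(u,\alpha(u))=1$. The matrices $M$ and $Q$ commute.

\begin{theorem}\label{thm:simple}
The algebra $C^*(\Lambda(E,\alpha,\Theta))$ is simple if and only if $B_\Theta$ has infinite order.
\end{theorem}

\begin{proof}
The $2$-graph $\Lambda=\Lambda(E,\alpha,\Theta)$ is strongly connected, so Lemma \ref{lem:period} applies. The sum of the entries of $M^{m_1}(MQ)^{m_2}$ is a strictly increasing function of $m_1+m_2$. Hence every period is a multiple of $e_2-e_1$.

A two-sided path is freely determined by its composable segments $x(j\one,(j+1)\one)$. So the formula
\[
x(j\one,(j+1)\one)=\alpha^j(w_{2j})\,\widehat{\alpha^j(w_{2j+1})}\qquad(j\in\Z)
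\]
identifies $x\in\Lambda^\Delta$ with a bi-infinite path $w$ of $E$. If $\tau$ denotes the left shift on such paths, then $\sigma^{\one}=\alpha\tau^2$. With $w'=\Theta_\ev w$, the factorization rule gives
\[
x(j\one,(j+1)\one)=\widehat{\alpha^j(w'_{2j})}\,\alpha^{j+1}(w'_{2j+1}).
\]
Therefore $(\sigma^{e_2}x)(j\one,(j+1)\one)=\alpha^{j+1}(w'_{2j+1})\,\widehat{\alpha^{j+1}(w'_{2j+2})}$, which says that $\sigma^{e_2}=\alpha\tau\Theta_\ev$. Since $\tau^{-1}\Theta_\ev\tau=\Theta_\od$, we obtain
\[
\sigma^{e_2-e_1}=\sigma^{-\one}(\sigma^{e_2})^2=\alpha B_\Theta .
\]
The automorphism $\alpha$ has finite order and commutes with $B_\Theta$. So $\Lambda$ has a period exactly when $B_\Theta$ has finite order.
\end{proof}

\begin{theorem}\label{thm:onevertex}
It is undecidable whether a given one-vertex $2$-graph has a period, or equivalently whether its $C^*$-algebra is nonsimple.
\end{theorem}

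\begin{proof}
Take $E^1=T$, $\alpha=\id$ and $\Theta=\theta$ from Lemma \ref{lem:gate}, and apply Theorems \ref{thm:simple} and \ref{thm:KO}.
\end{proof}

\section{Incompleteness}\label{sec:inc}

To pass from simplicity to Morita equivalence we must control the $K$-theory of $\Lambda(E,\alpha,\Theta)$. We first find the restrictions on the $K$-groups of a periodic $2$-graph, and then show that there are no others. The equality of ranks in the next lemma is due to Evans \cite{Eva}.

\begin{lemma}\label{lem:restrict}
Let $\Lambda$ be a finite $2$-graph, and write $K_j=K_j(C^*(\Lambda))$.
\begin{enumerate}
\item The groups $K_0$ and $K_1$ are finitely generated and have the same rank. If they are finite, they have the same order.
\item If $\Lambda$ is strongly connected and has a period, then their rank is even.
\end{enumerate}
\end{lemma}

\begin{proof}
We use Theorem \ref{thm:Evans}. The ranks agree because the Koszul complex has Euler characteristic zero. If $K_0$ is finite, then the free group $H_2$ vanishes, so $X$ and $Y$ have no common null vector. When they are simultaneously triangularized over $\mathbb C$, no diagonal position is therefore zero in both. Thus $\det(Y+tX)\ne0$ for some integer $t$. By (H1) and (H2), $H_1$ and $H_0$ are the kernel and cokernel of an endomorphism of the finite group $\coker(Y+tX)$. This proves (1).

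For (2), work over $\Q$. Let $U$ be the subspace on which $X$ and $Y$ are both nilpotent. It has a complement which is a direct sum of invariant subspaces, on each of which $X$ or $Y$ is invertible. So only $U$ contributes to the homology. Let $(a,b)$ be a period; by symmetry we may assume $b\neq0$. By Lemma \ref{lem:period}, $(1-X)^a(1-Y)^b=1$ on $U$. Taking logarithms of these unipotent operators gives
\[
Y=1-\exp\big(-\tfrac ab\log(1-X)\big)=g(X)X
\]
for a rational polynomial $g$. By (H1) we may replace $Y$ by $0$ on $U$. The rank of $K_0$ is then $\dim\coker(X|_U)+\dim\ker(X|_U)$, which is even.
\end{proof}

Permutation modules have been used to realize prescribed $K$-theoretic data by Katsura \cite{Kat}, among others. Here we need only cyclic groups and an explicit construction.

\begin{lemma}\label{lem:realize}
Let $G_0,G_1$ be finitely generated abelian groups of the same even rank, and of the same order if they are finite. There is a finite set $I$, with a permutation matrix $Q$ fixing an index $v$, which has the following property. For each $N$ one can compute an integer matrix $M$ indexed by $I$ such that $MQ=QM$, all entries of $M$ are at least $2$, $M(v,v)\ge N$, and the Koszul homology of $(1-M^t,1-(MQ)^t)$ satisfies
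\[
H_0\oplus H_2\cong G_0,\qquad H_1\cong G_1 .
\]
\end{lemma}

\begin{proof}
\emph{Step 1.} Call two square integer matrices $C,C'$ \emph{compatible} if there are positive integers $N_a$ with $N_bC_{ab}=N_aC'_{ab}$ for all $a,b$. Direct sums of compatible pairs are compatible. So are any two upper bidiagonal matrices with the same diagonal and positive superdiagonals, since we can choose the ratios $N_{a+1}/N_a$ freely. We claim that some compatible pair satisfies
\begin{equation}\label{eq:CC}
\coker C\oplus\ker C'\cong G_0,\qquad \coker C'\oplus\ker C\cong G_1 .
\end{equation}

Suppose the rank is $2h>0$. Write the torsion subgroups of $G_0$ and $G_1$ as $\bigoplus_{a=1}^{n-1}\Z/t_a$ and $\bigoplus_{a=1}^{n-1}\Z/t'_a$, allowing trivial summands. Let $C$ be the $n\times n$ matrix with superdiagonal $(t_a)$ and zeros elsewhere, and define $C'$ from $(t_a')$ in the same way. Adding a zero block of size $h-1$ to each gives \eqref{eq:CC}.

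Suppose the groups are finite. By taking direct sums, we may assume that both have order $p^n$ for a prime $p$ and $n\geq1$. (For trivial groups use $C=C'=(1)$.) The Jordan block of size $m$ with eigenvalue $p$ has cokernel $\Z/p^m$. So some $n\times n$ direct sum $C_0$ of such blocks has cokernel $G_0$. Form $C$ by replacing each zero on the superdiagonal of $C_0$ by $p^n$. Both matrices have determinant $p^n$, so $p^n$ annihilates both cokernels. As $C\equiv C_0\pmod{p^n}$, the cokernels are equal. Construct $C'$ from $G_1$ in the same way. The claim follows.

Finally, add a block $(1)$ with $N_a=1$ to both $C$ and $C'$. This does not affect \eqref{eq:CC}.

\emph{Step 2.} Let $I_0=\bigsqcup_a\Z/N_a$, and let $Q_0$ be the permutation matrix which adds $1$ in each summand. The last block of Step 1 gives a fixed index $v$. Put $g_{ab}=\gcd(N_a,N_b)$. Compatibility shows that $t_{ab}=C_{ab}g_{ab}/N_a$ is an integer. For $x\in\Z/N_a$ and $y\in\Z/N_b$, define
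\[
B(x,y)=\begin{cases}t_{ab}&\text{if }x\equiv y\pmod{g_{ab}},\\0&\text{otherwise.}\end{cases}
\]
Then $B$ commutes with $Q_0$. Its $(a,b)$ block has all column sums equal to $C_{ab}$ and all row sums equal to $C'_{ab}$. Summing over orbits identifies $\coker(1-Q_0^t)$ with a free abelian group on which $B$ induces $C$. The indicator vectors of the orbits form a basis of $\ker(1-Q_0^t)$ in which $B$ acts as $C'$.

\emph{Step 3.} Add one more fixed index to obtain $I$ and $Q=1\oplus Q_0$. Let $u\in\Z^{I_0}$ be the all-ones column vector. For a positive integer $\ell$, put
\[
\tilde B=\begin{pmatrix}1&0\\ \ell u&1\end{pmatrix}\begin{pmatrix}1&0\\0&B\end{pmatrix}\begin{pmatrix}1&\ell u^t\\0&1\end{pmatrix}
=\begin{pmatrix}1&\ell u^t\\ \ell u&B+\ell^2uu^t\end{pmatrix},
\qquad M=1+\tilde B^t .
\]
For large $\ell$, the entries of $M$ satisfy the required inequalities. The two triangular factors are invertible over $\Z$ and commute with $Q$. So the maps induced by $\tilde B$ on $\coker(1-Q^t)$ and $\ker(1-Q^t)$ have the same kernels and cokernels, up to isomorphism, as $C$ and $C'$ respectively.

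Now $1-M^t=-\tilde B$ and $1-(MQ)^t=(1-Q^t)+Q^t(1-M^t)$. By (H1) and (H2), $H_0\cong\coker C$, $H_2\cong\ker C'$, and $H_1$ is an extension of the free group $\ker C$ by $\coker C'$. The result follows from \eqref{eq:CC}.
\end{proof}

\begin{theorem}\label{thm:family}
Let $G_0,G_1$ be as in Lemma \ref{lem:realize}. From a reversible cellular automaton $F$ one can compute a finite, strongly connected $2$-graph $\Lambda_F$ such that $K_j(C^*(\Lambda_F))\cong G_j$ for $j=0,1$, and $C^*(\Lambda_F)$ is simple if and only if $F$ has infinite order.
\end{theorem}

\begin{proof}
Compute $T$ and $\theta$ by Lemma \ref{lem:gate}, and then $M$ by Lemma \ref{lem:realize} with $N=|T|^2$. Let $E$ have vertex set $I$ and edges $(u,j,w)$, $1\le j\le M(u,w)$, with range $u$ and source $w$. The permutation of $I$ given by $Q$ extends to an automorphism $\alpha(u,j,w)=(\alpha(u),j,\alpha(w))$ of $E$, which fixes every loop at $v$. Choose $|T|^2$ of these loops, take $\Theta$ from Lemma \ref{lem:belt}, and put $\Lambda_F=\Lambda(E,\alpha,\Theta)$. Theorems \ref{thm:Evans} and \ref{thm:simple} give the two assertions.
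\end{proof}

\begin{theorem}\label{thm:dichotomy}
Let $\Gamma$ be a finite $2$-graph with $C^*(\Gamma)$ simple. Let $[\Gamma]$ be the set of finite $2$-graphs whose $C^*$-algebras are Morita equivalent to $C^*(\Gamma)$.
\begin{enumerate}
\item If $K_0(C^*(\Gamma))$ has even rank, then $[\Gamma]$ is not recursively enumerable.
\item If $K_0(C^*(\Gamma))$ has odd rank, then $[\Gamma]$ is decidable.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) By Lemma \ref{lem:restrict}(1), Theorem \ref{thm:family} applies to $G_j=K_j(C^*(\Gamma))$. If $F$ has infinite order, then $\Lambda_F\in[\Gamma]$ by Theorem \ref{thm:KPh}. If $F$ has finite order, then $C^*(\Lambda_F)$ is not simple, so $\Lambda_F\notin[\Gamma]$. An enumeration of $[\Gamma]$ would therefore give an enumeration of the automata of infinite order, contradicting Theorem \ref{thm:KO}.

(2) Given a finite $2$-graph $\Lambda$, compute a minimal nonempty hereditary set $H\subseteq\Lambda^0$ and its saturation. If the saturation is not $\Lambda^0$, it gives a nontrivial ideal of $C^*(\Lambda)$ \cite[Theorem 5.2]{RSY}, and $\Lambda\notin[\Gamma]$. Otherwise $C^*(\Lambda)$ is Morita equivalent to $P_HC^*(\Lambda)P_H$ (see \cite[Theorem 2.11]{EFG}), and this corner is $C^*(H\Lambda)$ by gauge-invariant uniqueness. The $2$-graph $H\Lambda$ is strongly connected, by minimality of $H$.

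Compute its $K$-groups by Theorem \ref{thm:Evans}. If they differ from those of $C^*(\Gamma)$, then $\Lambda\notin[\Gamma]$. If they agree, their rank is odd, so $H\Lambda$ has no period by Lemma \ref{lem:restrict}(2). Then $C^*(H\Lambda)$ is simple, and $\Lambda\in[\Gamma]$ by Theorem \ref{thm:KPh}.
\end{proof}

\begin{example}
Case (1) includes every simple algebra of a finite $2$-graph with finite $K$-theory. Case (2) also occurs. Let $h_0,h_1,h_2,h_3$ be the orthogonal column vectors
\[
(1,1,1,1)^t,\quad(1,1,-1,-1)^t,\quad(1,-1,1,-1)^t,\quad(1,-1,-1,1)^t,
\]
and put $M_j=1+h_0h_0^t+h_jh_3^t$ for $j=1,2$. These nonnegative matrices commute, so they are the vertex matrices of a $2$-graph, and $M_1$ is irreducible. Over $\Q$, the common kernel of $X$ and $Y$ is spanned by $h_3$, and the sum of their images is spanned by $h_0$ and $h_3$. So $K_0$ has rank $1+2=3$. By Lemmas \ref{lem:restrict} and \ref{lem:period}, the algebra is simple for every choice of factorization rule.
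\end{example}

\begin{definition}
An \emph{effective list of moves} is an r.e.\ set $\mathcal R$ of pairs of finite higher-rank graphs, possibly of different ranks, such that the two graphs in each pair have Morita equivalent $C^*$-algebras. We call the equivalence relation generated by $\mathcal R$ and isomorphism \emph{$\mathcal R$-equivalence}.
\end{definition}

Any finite collection of moves which preserve Morita equivalence, and have decidable hypotheses and computable outputs, gives an effective list. Examples are the moves of \cite{ERRS} on finite source-free graphs, the moves of \cite{EFG}, and contraction.

\begin{theorem}\label{thm:main}
Let $k\ge2$. The set $\mathcal S_k$ of finite $k$-graphs $\Lambda$ with $C^*(\Lambda)\cong\cO_2$ is not recursively enumerable. For every effective list of moves $\mathcal R$, the set $\mathcal S_k$ contains infinitely many pairwise $\mathcal R$-inequivalent $k$-graphs. The same holds for each set $[\Gamma]$ in Theorem \ref{thm:dichotomy}(1).

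In particular, Morita equivalence of the $C^*$-algebras of finite $k$-graphs is undecidable, and no effective list of moves generates it.
\end{theorem}

\begin{proof}
Take $\Lambda_F$ from Theorem \ref{thm:family} with $G_0=G_1=0$. Let $\Lambda_F'$ be its product with $k-2$ copies of the $1$-graph with one vertex and two loops. By \cite[Corollary 3.5]{KP},
\[
C^*(\Lambda'_F)\cong C^*(\Lambda_F)\otimes\cO_2^{\otimes(k-2)}.
\]
If $F$ has infinite order, then $C^*(\Lambda_F)\cong\cO_2$ by Theorem \ref{thm:KPh}, and $\Lambda'_F\in\mathcal S_k$ because $\cO_2\otimes\cO_2\cong\cO_2$. If $F$ has finite order, then $C^*(\Lambda'_F)$ is not simple. So $\mathcal S_k$ is not r.e., by Theorem \ref{thm:KO}.

By Theorem \ref{thm:KPh}, $\mathcal S_k$ is a full Morita equivalence class of finite $k$-graphs. The $k$-graphs which are $\mathcal R$-equivalent to a given one form an r.e.\ set, since we can list all finite chains of moves. If $\mathcal S_k$ met only finitely many $\mathcal R$-classes, it would be a finite union of such sets, and hence r.e. The same argument applies to $[\Gamma]$.
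\end{proof}

The same examples separate the analytic and algebraic forms of Morita equivalence. Let $\KP(\Lambda)$ denote the Kumjian--Pask algebra over $\Q$. It is simple exactly when $C^*(\Lambda)$ is simple \cite[Theorem 6.1]{ACHR}. For finite $\Lambda$, the Cuntz--Krieger relations on vertices and edges give a finite presentation of it.

\begin{corollary}\label{cor:KP}
Each set $\mathcal S_k$ with $k\geq2$, and each set $[\Gamma]$ in Theorem \ref{thm:dichotomy}(1), contains infinitely many graphs whose Kumjian--Pask algebras over $\Q$ are pairwise not Morita equivalent.
\end{corollary}

\begin{proof}
Suppose not, and let the simple algebras $S_1,\dots,S_m$ represent the finitely many classes. Let $R_F$ be the Kumjian--Pask algebra of $\Lambda'_F$ or $\Lambda_F$, as appropriate. Then $F$ has infinite order exactly when $R_F$ is Morita equivalent to some $S_j$. It suffices to show that this condition is r.e.

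Since $S_j$ is simple, it is Morita equivalent to $R_F$ exactly when there are an idempotent $e\in M_n(R_F)$, an identity $1=\sum_la_leb_l$ in $M_n(R_F)$, and a unital homomorphism from $S_j$ onto $eM_n(R_F)e$. Inserting the identity between consecutive letters of a word shows that this corner is generated by the elements $ea_le$, $eb_le$ and $eb_lga_{l'}e$, where $g$ runs through a finite generating set of $M_n(R_F)$. So the equivalence is witnessed by finitely many elements satisfying finitely many equations in $R_F$. The valid equations in a finitely presented $\Q$-algebra can be enumerated, so we can search for a witness.
\end{proof}

\begin{remark}
The proof of Theorem \ref{thm:conME} also realizes $\KP(\Lambda_c)$ as a full corner of $\KP(\Lambda)$, if we use the graded uniqueness theorem \cite[Theorem 4.1]{ACHR} for injectivity. So the graphs in Corollary \ref{cor:KP} cannot be joined by contractions and their inverses, even if infinite $k$-graphs are allowed at the intermediate stages.
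\end{remark}

\begin{remark}
Theorem \ref{thm:main} does not exclude moves with undecidable hypotheses. For example, changing the factorization rule of a finite $2$-graph preserves Morita equivalence \emph{provided that both algebras are simple}, by Theorems \ref{thm:KPh} and \ref{thm:Evans}. Our result says that every complete finite list must contain a move which is non-effective, as this one is. We have proved the parity dichotomy only for $k=2$. We also do not know an explicit list of moves which generates diagonal-preserving Morita equivalence when the gauge actions are ignored.
\end{remark}

\end{document}
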